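\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\lw}{lw}
\DeclareMathOperator{\conv}{conv}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\wpow}[1]{{\textstyle\bigwedge^{#1}}}

\begin{document}

\title{The length of the linear strand of a toric surface}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Castryck, Cools, Demeyer and Lemmens bounded the length of the linear strand of a toric surface in terms of the lattice width of its polygon. They conjectured that the bound is sharp and proved this in several cases, partly through a large computer calculation. We give one computer-free argument that covers all polygons. It combines a vanishing theorem for curves, proved on symmetric products, with a count of the pencils on a general hyperplane section.
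\end{abstract}

\small
\tableofcontents
\normalsize

\section{Introduction}

Fix a field of characteristic $0$ and a two-dimensional lattice polygon $\Delta\subseteq\RR^2$ with $N$ lattice points. The corresponding monomials span a space $V_\Delta$ of Laurent polynomials and parametrize a toric surface $X_\Delta\subseteq\PP^{N-1}$. We study the linear strand $b_1,b_2,\dots$ of its graded Betti table, where $b_p=\beta_{p,p+1}$. These numbers do not change under field extension, so we work over $\CC$.

The lattice width $\lw(\Delta)$ is the smallest length of the image of $\Delta$ under a non-zero integral linear form. We write $\Delta^{(1)}$ for the hull of the interior lattice points and $\cong$ for unimodular equivalence. Put
\[ \Sigma=\conv\{(0,0),(1,0),(0,1)\},\qquad \Upsilon_d=\conv\{(-1,-1),(d,0),(0,d)\}, \]
and $\Upsilon=\Upsilon_1$. Finally let
\[ c(\Delta)=\begin{cases}\lw(\Delta)-1&\text{if $\Delta\cong d\Sigma$ or $\Delta\cong\Upsilon_d$ with $d\geq2$, or $\Delta\cong2\Upsilon$,}\\ \lw(\Delta)&\text{otherwise.}\end{cases} \]

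\begin{theorem}\label{main}
For every $\Delta\not\cong\Sigma,\Upsilon$ one has $\min\{\,\ell\mid b_{N-\ell}\neq0\,\}=c(\Delta)+2$.
\end{theorem}

This is Conjecture~1.6 of Castryck, Cools, Demeyer and Lemmens~\cite{CCDL}. Their main theorem \cite[Thm.\,1.8]{CCDL} asserts the inequality $\leq$, together with equality in the following situations:
\begin{itemize}
\item $N\leq32$ or $\lw(\Delta)\leq6$;
\item $\Delta$ contains a polygon of the same width, not of the form $d\Sigma,\Upsilon_d,2\Upsilon$, for which equality holds;
\item $\Delta$ is the interior hull of another polygon, assuming Green's conjecture for the relevant curves.
\end{itemize}
Theorem~\ref{main} contains all of these statements.

The existing proof of the first item uses a computation on $583\,095$ polygons, which took $1006$ core-days, and the classification of minimal polygons in~\cite{CL}. The third item is proved in~\cite{CCDL2}, using the determination of the Clifford index of curves on toric surfaces~\cite{CC2,Kaw}. Its hypothesis has been established by Lelli-Chiesa~\cite{LC} in many cases, and recently by Geiger and Kretschmer~\cite{GK} for all anticanonical rational surfaces. Both papers rest on Aprodu's criterion~\cite{Ap2}, and so on the theorems of Voisin~\cite{Vo} and Hirschowitz--Ramanan~\cite{HR}. We know of no earlier proof for arbitrary $\Delta$.

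The proof below uses none of these results and no statement from~\cite{CCDL}. Apart from textbook algebraic geometry, it needs three facts about plane polygons, which are stated in Section~\ref{sec:conclusion}.

In Section~\ref{sec:koszul} we obtain all upper bounds from a single cycle. What remains is the vanishing of $b_{N-1-c(\Delta)}$, which can be tested on a hyperplane section. In Section~\ref{sec:curves} we show that such a vanishing holds on any curve with few pencils. In Section~\ref{sec:pencils} we count the pencils. In Section~\ref{sec:conclusion} we put the pieces together.

\begin{remark}
The study of syzygies on symmetric products goes back to Voisin~\cite{Vo} and Ein--Lazarsfeld~\cite{EL}. Closest to Section~\ref{sec:curves} is the work of Niu and Park~\cite{NP}, from which we take the device of pushing the incidence divisor on a product of two symmetric products down to either factor. What we add is the comparison between $n-1$ and $n$ points, and its application to a syzygy with trace zero.

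Section~\ref{sec:pencils} follows the pattern of the parameter counts in~\cite{AF,GK,LC}. Its first-order argument is modelled on Pareschi's~\cite{Pa}. The dichotomy it produces is that of Donagi and Morrison~\cite{DM}, which we obtain by factoring Laurent polynomials instead of using vector bundles.
\end{remark}

\section{Koszul cohomology and the upper bound}\label{sec:koszul}

For a line bundle $L$ on a variety, with $V=H^0(L)$, the space $K_{p,1}(L)$ is the middle cohomology of
\[ \wpow{p+1}V\xrightarrow{\ \delta\ }\wpow{p}V\otimes V\xrightarrow{\ \delta\ }\wpow{p-1}V\otimes H^0(2L). \]
For $V=V_\Delta$ its dimension is $b_p$. By minimality of the resolution, if $b_p=0$ for some $p\geq1$ then all later entries of the linear strand vanish too.

\subsection{One cycle}

The next lemma is the monomial case of the non-vanishing theorem of Green and Lazarsfeld \cite[I, Appendix]{Gr}.

\begin{lemma}\label{cycle}
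If $F,H\subseteq\ZZ^2$ each have at least two elements and $F+H\subseteq\Delta$, then $b_{|F|+|H|-3}\neq0$.
\end{lemma}

\begin{proof}
Order $\ZZ^2$ lexicographically. Translate $F$, $H$ and $\Delta$ so that $\min F=\max H=0$. Then $F,H\subseteq\Delta$ and $F\cap H=\{0\}$. Write $e_S$ for the wedge product of the monomials $x^P$ with $P\in S$. In the Koszul algebra with Laurent polynomial coefficients, the product
\[ z=\delta(e_F)\,\delta(e_{H\setminus\{0\}})=\sum_{P\in F,\ Q\in H\setminus\{0\}}\pm\, e_{(F\cup H)\setminus\{P,Q\}}\otimes x^{P+Q} \]
is a cycle, and it lies in $\wpow{|F|+|H|-3}V_\Delta\otimes V_\Delta$.

Suppose $z$ is a combination of elements $\delta(e_S)$. These have pairwise disjoint sets of terms. A term of $z$ with $P\neq0$ then comes from the disjoint union $S$ of $(F\cup H)\setminus\{P,Q\}$ and $\{P+Q\}$. Hence $P+Q\notin F\cup H$. The other terms of $\delta(e_S)$ have $P+Q$ in their wedge factor, whereas no term of $z$ does. This is a contradiction.
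\end{proof}

\begin{lemma}\label{segments}
A two-dimensional lattice polygon $G\not\cong\Sigma,\Upsilon$ contains a sum of two lattice segments of positive length.
\end{lemma}

\begin{proof}
This is clear if $G$ has three collinear lattice points. If not, no two of its lattice points are congruent modulo $2$, so there are at most four, and any three span a triangle without further lattice points on its edges. Three points give $\Sigma$. Four points give a parallelogram if they are in convex position, and $\Upsilon$ otherwise.
\end{proof}

\begin{proof}[Proof of the inequality $\leq$ in Theorem~\ref{main}]
Assume $\Delta\subseteq\RR\times[0,d]$ with $d=\lw(\Delta)$. At least $N-d-1$ lattice points of $\Delta$ have their right neighbour in $\Delta$. If $N-d-1\geq2$, let $H$ consist of $N-d-1$ such points and let $F=\{(0,0),(1,0)\}$. This gives $b_{N-d-2}\neq0$. Otherwise $N-1\leq d+2$, and $b_1\neq0$ by the two lemmas.

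For $d\Sigma$ and $\Upsilon_d$ take the lattice points of $\Sigma$ and of $(d-1)\Sigma$, which gives $b_{d(d+1)/2}\neq0$. For $2\Upsilon$ take those of $\Upsilon$ twice, which gives $b_5\neq0$. In these three cases the index equals $N-\lw(\Delta)-1$.
\end{proof}

\subsection{Removing a point from a curve}

The following is a form of Aprodu's projection lemma~\cite{Ap1}.

\begin{lemma}\label{project}
Let $L$ be a line bundle on a smooth projective curve, let $x$ be a point that is not a base point of $L$, and let $p\geq1$. If $K_{p,1}(L-x)=0$ then $K_{p+1,1}(L)=0$.
\end{lemma}

\begin{proof}
View an element of $\wpow{p+1}V\otimes V$ as a section $\Phi(t_0;t_1,\dots,t_{p+1})$ of $L^{\boxtimes(p+2)}$ that is alternating in $t_1,\dots,t_{p+1}$. It is a cycle exactly when it vanishes on $t_0=t_1$, and a boundary exactly when it is also alternating in $t_0,t_1$. So if $\Phi$ is a cycle but not a boundary, setting $t_{p+1}=y$ gives a non-zero class in $K_{p,1}(L-y)$ for general $y$. By semicontinuity $K_{p,1}(L-x)\neq0$.
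\end{proof}

\section{A vanishing theorem for curves}\label{sec:curves}

In this section $C$ is any smooth connected projective curve of genus $g$, and $D$ is a sum of $\nu\geq1$ distinct points. Put $V=H^0(K_C+D)$, which has dimension $g+\nu-1$.

Let $C_m$ be the $m$th symmetric product. For $x\in C$ let $H_x\subseteq C_m$ be the locus of divisors containing $x$, and extend this notation additively. The $H_x$ with $x\in D$ meet transversally. Let $Y_m$ be the blow-up of their intersection, with exceptional divisor $E$. For $\nu=1$ this means $Y_m=C_m$ and $E=H_x$.

A point of $Y_m$ is a pair $(Z,\ell)$, where $Z\in C_m$ and $\ell$ is a line in the $\nu$-dimensional space $\cO(Z)|_D$ containing the image of the constant function $1$. Define
\[ W_m=\{\,(Z,\ell)\in Y_m\mid \varphi|_D\in\ell\text{ for some non-constant }\varphi\in H^0(\cO(Z))\,\}. \]
Throughout, the empty set has dimension $-\infty$.

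\begin{theorem}\label{vanishing}
Write $\dim V=n+r$ with $n>r\geq1$. If the gonality of $C$ exceeds $r$ and $\dim W_n\leq n-r-1$, then $K_{n-1,1}(K_C+D)=0$.
\end{theorem}

A syzygy will give a cohomology class $\xi_m$ on $Y_m$ for $m=n-1,n$. The bound on $W_n$ forces $\xi_n=0$. The bound on the gonality then forces $\xi_{n-1}=0$. The syzygy is recovered from the difference.

\subsection{Three complexes}

Fix an effective divisor $P$ of large degree that is disjoint from $D$. Let $\cR'\subseteq\cR$ be the complexes of vector bundles on $Y_m$, in degrees $0$ and $1$, with fibres
\begin{align*}
\cR':&\quad H^0(\cO(Z+P-D))\longrightarrow\cO(Z+P)/\cO(Z),\\
\cR:&\quad \{\varphi\in H^0(\cO(Z+P))\mid\varphi|_D\in\ell\}\longrightarrow\cO(Z+P)/\cO(Z).
\end{align*}
The complex $\cR'$ is pulled back from $C_m$, where it represents the derived direct image of $\cO(Z-D)$ from $C\times C_m$. The lines $\ell$ form the diagonally embedded subbundle $\cO(E)\subseteq\bigoplus_{x\in D}\cO(H_x)$. Thus the local sections of $\cR^0$ are the rational functions with poles bounded by $Z+P$ that take the same value at all points of $D$.

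Let $\cN$ be the quotient of $\cR$ by the constants. We have exact sequences
\begin{equation}\label{two}
0\to\cR'\to\cR\to\cO(E)\to0,\qquad 0\to\cO\to\cR\to\cN\to0.
\end{equation}
The differential of $\cN$ is injective on the fibres outside $W_m$. Its cokernel $Q_m$ is a quotient of the trivial bundle with fibre $H^1(\cO(-D))=V^*$. At a general divisor $t_1+\dots+t_m$ it is the quotient of $V^*$ by the evaluations at the $t_i$.

Symmetric powers of complexes are taken in the graded sense. So $S^r\cN$ is a complex of vector bundles in degrees $0,\dots,r$ with top cohomology sheaf $\wpow{r}Q_m$, and it has no other cohomology outside $W_m$. We write $H^i$ for hypercohomology.

\subsection{Adding a point}

For $m=n-1,n$ choose smooth projective $\mathfrak S_m$-equivariant birational models $\widetilde Y_m\to C^m$ that map to $Y_m$, such that forgetting the last point is a morphism $\widetilde Y_n\to\widetilde Y_{n-1}$. Quotient singularities are rational. Hence the cohomology of a complex of vector bundles on $Y_m$ is the invariant part of the cohomology of its pull-back to $\widetilde Y_m$.

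On these models the divisors $Z$, $H_x$ and $E=\min_xH_x$ can only grow when a point is added. The resulting inclusions of sheaves of rational functions map each complex $\mathcal F$ considered below from its version for $n-1$ to its version for $n$. Averaging over $\mathfrak S_n$ gives maps
\[ \tau:H^i(Y_{n-1},\mathcal F)\to H^i(Y_n,\mathcal F), \]
which commute with the long exact sequences we use.

Call $\mathcal F$ \emph{stable} if $\tau$ is bijective for $i<n$ and injective for $i=n$. By the five lemma, an extension of stable complexes is stable, and so is the kernel of a surjection between stable complexes.

\begin{lemma}\label{transfer}
If $n$ and the gonality of $C$ both exceed $r$, then $\tau$ is injective on $H^r(Y_{n-1},S^r\cN)$.
\end{lemma}

\begin{proof}
We claim that $S^s\cR'\otimes\cO(jE+H_A)$ is stable whenever $s,j\geq0$, the divisor $A$ is effective, and $s+j+\deg A\leq r$. We use induction on $j$.

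Let $j=0$. The complex is a direct summand of $\cR'^{\otimes s}\otimes\cO(H_A)$. By the K\"unneth formula, the cohomology of the latter is the $\mathfrak S_m$-invariant cohomology of the line bundle
\[ \big(\cO(-D)^{\boxtimes s}\boxtimes\cO(A)^{\boxtimes m}\big)\Big(\sum_{i,i'}\{y_i=t_{i'}\}\Big)\quad\text{on } C^s\times C^m, \]
with coordinates $y_i$ on $C^s$ and $t_{i'}$ on $C^m$.

Now project to $C^s$. The divisor $A+\sum y_i$ has degree at most $r$, so its only sections are the constants. Consequently the spaces $H^1(\cO(A+\sum y_i))$ form a vector bundle $\mathcal H$ on $C^s$. By K\"unneth again, the invariant part of the $i$th direct image is $\wpow{i}\mathcal H\otimes\cO(-D)^{\boxtimes s}$ for $i\leq m$, and is zero for $i>m$. On these sheaves $\tau$ is multiplication by the section $1$, which is an isomorphism for $i<n$. For $i\geq n$ its source is zero. So the cone of the map of direct images lies in degrees $\geq n$, which gives stability.

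For $0<j<\nu$ the twist by $\cO(jE)$ does not change the cohomology, because we blew up a smooth centre of codimension $\nu$.

For $j\geq\nu$ we use that the divisors $H_x-E$ have no common point. Their Koszul complex
\[ 0\to\cO(jE)\to\bigoplus_{x\in D}\cO((j-1)E+H_x)\to\dots\to\cO((j-\nu)E+H_D)\to0 \]
is therefore exact. Tensor it with $S^s\cR'\otimes\cO(H_A)$. All terms after the first are stable by induction, so the first is stable too. This proves the claim.

By \eqref{two}, $S^k\cR$ has a filtration with quotients $S^{k-j}\cR'\otimes\cO(jE)$. So it is stable for $k\leq r$. Also by \eqref{two}, we have an exact sequence $0\to S^{r-1}\cR\to S^r\cR\to S^r\cN\to0$, and hence an exact sequence
\[ H^r(S^{r-1}\cR)\to H^r(S^r\cR)\to H^r(S^r\cN)\to H^{r+1}(S^{r-1}\cR). \]
Since $r+1\leq n$, the map $\tau$ is bijective on the first two terms and injective on the last. So it is injective on the third.
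\end{proof}

\begin{proof}[Proof of Theorem~\ref{vanishing}]
Let $z\in\wpow{n-1}V\otimes V$ be a cycle. The composition of $\delta:\wpow{n}V\to\wpow{n-1}V\otimes V$ with the wedge product is multiplication by $\pm n$. After subtracting a boundary we may therefore assume that $z$ has trace zero, meaning that its image in $\wpow{n}V$ vanishes. We show that $z=0$.

As $C$ is not rational, $W_1$ is empty. So $Q_1$ is a vector bundle on $Y_1=C$. Its fibre at $t$ is $V^*/\langle e_t\rangle$ for a vector $e_t$, which for general $t$ is evaluation at $t$. Identify $\wpow{n-1}V$ with $\wpow{r+1}V^*$, and let $z(t)\in\wpow{r+1}V^*$ be the contraction of the last factor of $z$ with $e_t$. The cycle condition says that $e_t\wedge z(t)=0$. Hence
\[ z(t)=\xi(t)\wedge e_t\quad\text{for a unique }\xi\in H^0(C,\wpow{r}Q_1)=H^r(Y_1,S^r\cN). \]
The trace condition reads
\begin{equation}\label{trace}
\big(\xi(t_1)+\dots+\xi(t_n)\big)\wedge e_{t_1}\wedge\dots\wedge e_{t_n}=0.
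\end{equation}

Pull $\xi$ back along the $m$ projections $\widetilde Y_m\to C$, apply the inclusions used to define $\tau$, and add. This gives invariant classes $\xi_m\in H^r(Y_m,S^r\cN)$ with $\tau(\xi_{n-1})=\frac{n-1}{n}\xi_n$. The value of $\xi_m$ at a general point is the image of $\sum\xi(t_i)$ in $\wpow{r}Q_m$.

Outside $W_n$ the bundle $Q_n$ has rank $r$, so \eqref{trace} says that $\xi_n$ vanishes on $Y_n\setminus W_n$. Since $W_n$ has codimension at least $r+1$, the local cohomology of a vector bundle along $W_n$ vanishes in degrees $\leq r$. As $S^r\cN$ sits in non-negative degrees, it follows that $H^r_{W_n}(S^r\cN)=0$. Therefore $\xi_n=0$.

By Lemma~\ref{transfer} also $\xi_{n-1}=0$. So \eqref{trace} remains true without the summand $\xi(t_n)$. Subtracting gives $z(t_n)\wedge e_{t_1}\wedge\dots\wedge e_{t_{n-1}}=0$ for general $t_1,\dots,t_n$. The $e_t$ span $V^*$, so $z=0$.
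\end{proof}

\subsection{Reformulation in terms of pencils}

Let $c\geq2$ be an integer and let $\deg D=3$. Write $\mathcal P_0(k)\subseteq C_k$ for the set of divisors $Z$ such that $|Z|$ is a base point free pencil. Write $\mathcal P_1(k)$ for the subset where this pencil has a member containing $D$. For $\varepsilon\in\{0,1\}$ consider the condition
\begin{equation}\tag{$P_\varepsilon$}
\dim\mathcal P_\varepsilon(k)\leq k-c+1-\varepsilon\quad\text{for all }k\leq g+2-c+\varepsilon.
\end{equation}

\begin{corollary}\label{criterion}
Assume $g\geq2c-3$ and $(P_0)$.
\begin{enumerate}
\item[(a)] If $c\geq3$ then $K_{g+1-c,1}(K_C)=0$.
\item[(b)] If $(P_1)$ holds as well, then $K_{g+2-c,1}(K_C+D)=0$.
\end{enumerate}
\end{corollary}

\begin{proof}
Condition $(P_0)$ applies to all $k\leq c-1$, so the gonality is at least $c$. Let $C^i_k=\{Z\in C_k\mid\dim|Z|\geq i\}$. We first show by induction that
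\[ \dim C^1_k\leq k-c+1\quad\text{and}\quad\dim C^2_{k+1}\leq k-c+1\qquad\text{for }k\leq g+2-c. \]
The first bound follows from $C^1_k=\mathcal P_0(k)\cup(C^1_{k-1}+C)\cup C^2_k$. For the second, let $Z+t\in C^2_{k+1}$. Either $Z\in C^2_k$, or $Z\in C^1_k$ and $t$ is one of the finitely many base points of the non-empty system $|K_C-Z|$.

For (a), apply Theorem~\ref{vanishing} to a single point in place of $D$, with $n=g+2-c$ and $r=c-2$. Here $V=H^0(K_C)$ and $W_n=C^1_n$.

For (b), take $n=g+3-c$ and $r=c-1$. We must check that $\dim W_n\leq n-c$. A point $(Z,\ell)$ of $W_n$ is of one of the following kinds.
\begin{itemize}
\item $Z$ is disjoint from $D$. Then $Z\in C^2_n$, or $Z\in\mathcal P_1(k)+C_{n-k}$ for some $k\leq n$.
\item $Z$ contains some $x\in D$, but not all of $D$. Then the $x$-component of $\ell$ vanishes, so $Z-x\in C^1_{n-1}$.
\item $Z\in D+C^1_{n-3}$, and $\ell$ varies in a projective plane.
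\item $Z\geq D$, and some $\varphi\in H^0(\cO(Z))$ restricts to a generator of $\ell$.
\end{itemize}
Each of the first three kinds has dimension at most $n-c$. A point of the last kind is a limit of points of the first two kinds, namely of the divisors of the sections $1+s\varphi$ as $s\to0$.
\end{proof}

\begin{remark}
The statement of part (a) is known. It is Aprodu's criterion~\cite{Ap2}, and for $g=2c-3$ it is the theorem of Voisin and Hirschowitz--Ramanan on curves of odd genus and maximal gonality~\cite{HR,Vo}. The proof above is independent of theirs.
\end{remark}

\section{Pencils on a general hyperplane section}\label{sec:pencils}

\subsection{Choice of the curve}\label{sec:choice}

Let $X$ be a smooth projective toric surface whose fan contains both normal rays of every lattice segment in $\Delta$. Write $T$ for its torus and $\partial=X\setminus T$ for its boundary, an anticanonical cycle of rational curves. Every lattice polygon $G\subseteq\Delta$ defines a base point free divisor class on $X$, again written $G$. Intersection numbers of such classes are mixed volumes.

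Let $L$ be the class of $\Delta$. Put $M=L-\partial$ and $V^\circ=H^0(X,M)=V_{\Delta^{(1)}}$, and assume $g=\dim V^\circ\geq1$. A general $f\in V_\Delta$ defines a smooth connected curve $C$ of genus $g$. It meets $\partial$ transversally in a divisor $B$ of degree $N-g$, and adjunction gives
\[ V^\circ=H^0(K_C),\qquad V_\Delta/\CC f=H^0(K_C+B). \]

The divisor $B$ depends only on the boundary coefficients of $f$. We choose these very general, so that the following holds:
\begin{quote}
$(\star)$ no curve on $X$ cuts out a proper non-zero subdivisor of $B$ on $\partial$.
\end{quote}
Indeed, the points of $B$ satisfy just one multiplicative relation, and it involves all of them. So the class in $\operatorname{Pic}(\partial)$ of a proper non-zero subdivisor varies with $f$, while $\operatorname{Pic}(X)$ is countable. Every curve on $X$ meets $\partial$, so $(\star)$ implies that all elements of $f+V^\circ$ are irreducible. We then take $f$ general in this affine space.

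By Carath\'eodory's theorem, $\Delta$ has three edges whose normals do not lie in an open half-plane. Let $D\leq B$ consist of one point on each of the three corresponding components of $\partial$. Put
\[ U_0=V^\circ+\CC f,\qquad U_1=\{h\in V_\Delta\mid h\text{ vanishes on }B-D\}. \]
Then $U_0\subseteq U_1$, and $U_\varepsilon/\CC f=H^0(K_C+\varepsilon D)$ has dimension $g+2\varepsilon$. These spaces do not change when $f$ moves in $f+V^\circ$.

After removing the base points $B-D$, the space $U_1/V^\circ$ becomes the complete linear system of $\cO_\partial(D)$. It defines a morphism $\pi:\partial\to\PP^2$. This maps the three chosen components isomorphically to the sides of a triangle and contracts the other components to its vertices.

\subsection{The count}

\begin{theorem}\label{pencils}
Let $2\leq c\leq\lw(\Delta)$. Suppose that every two-dimensional lattice polygon $G\subseteq\Delta$ satisfies
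\begin{equation}\label{numerical}
G\cdot M\geq2G^2-1\quad\Longrightarrow\quad G\cdot(M-G)\geq c-2.
\end{equation}
Then $(C,D)$ satisfies $(P_0)$ and $(P_1)$.
\end{theorem}

\begin{proof}
Fix $\varepsilon$ and $k\leq g+2-c+\varepsilon$, and write $U=U_\varepsilon$. The set $\mathcal P_\varepsilon(k)$ is a union of pencils, so it is enough to count divisors $Z=z_1+\dots+z_k$ that are general in their pencil. Such a $Z$ is reduced and lies in $T$. It is the polar divisor of a function $\varphi$ that vanishes on $\varepsilon D$. The residue theorem gives non-zero scalars $\lambda_i$ with
\begin{equation}\label{relation}
\sum_i\lambda_ih(z_i)=0\quad\text{for all }h\in U.
\end{equation}
Since $h^0(Z)=2$, up to scaling this is the only linear relation among the evaluations of $V^\circ$ at the $z_i$.

\medskip\noindent\emph{Step 1: unobstructed pencils.}
The pairs $(Z,\lambda)$ lie in the zero fibre of the map $(C\cap T)^k\times\CC^k\to(U/\CC f)^*$ defined by \eqref{relation}. The cokernel of its differential is dual to $H^0(K_C+\varepsilon D-2Z)$. The divisors $Z$ for which this space vanishes thus form a set of dimension at most
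\[ 2k-(g+2\varepsilon)-1\leq k-c+1-\varepsilon. \]
So from now on we may assume that there is a non-zero $\omega\in H^0(K_C+\varepsilon D-2Z)$.

\medskip\noindent\emph{Step 2: the pencil extends to $X$.}
Represent $\omega,\varphi\omega,\varphi^2\omega$ by $h_0\in U$ and $h_1,h_2\in V^\circ$, taking $h_0\in V^\circ$ if $\omega$ is holomorphic. Then $h_0h_2-h_1^2=fq$ with $q\in V^\circ$. Let $u$ be the function $q/h_0$ on $C$. Differentiating in any local trivialization of $L$ gives the identity of $1$-forms on $X$
\begin{equation}\label{derivative}
dh_2-2\varphi\,dh_1+\varphi^2dh_0=u\,df\quad\text{along }C.
\end{equation}
As $df$ vanishes nowhere on $C$, the poles of $u$ are bounded by $2Z$.

We claim that $u$ is constant on a general fibre $\{\varphi=s\}=y_1+\dots+y_k$. This fibre also satisfies a relation \eqref{relation}, say with coefficients $\mu_i\neq0$. Consider the variety of all $(f',y,\mu)\in(f+V^\circ)\times T^k\times\CC^k$ such that $f'(y_i)=0$ and $\mu$ is a relation on $U$. Stratify it into smooth pieces. Because $f$ is general, generic smoothness shows that each $\dot f\in V^\circ$ lifts to a tangent vector $(\dot f,\dot y,\dot\mu)$ at our point. Thus
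\[ \dot f(y_i)+df(\dot y_i)=0,\qquad\sum_i\big(\dot\mu_ih(y_i)+\mu_i\,dh(\dot y_i)\big)=0\quad\text{for all }h\in U. \]
Take $h=h_2-2sh_1+s^2h_0$. It vanishes at the $y_i$, and there $dh=u\,df$ by \eqref{derivative}. Hence $\sum\mu_iu(y_i)\dot f(y_i)=0$ for all $\dot f\in V^\circ$. The claim follows from the uniqueness of the relation.

So $u=u_0+u_1\varphi+u_2\varphi^2$ with constants $u_i$. If $\omega$ has a pole then $u_0=0$, because $u\omega$ is holomorphic. In either case $q=u_0h_0+u_1h_1+u_2h_2$, as both sides lie in $V^\circ$ and agree on $C$. Therefore
\[ (h_0-u_2f)(h_2-u_0f)=h_1^2+u_1fh_1+u_0u_2f^2=(h_1+\gamma f)(h_1+\gamma'f) \]
for suitable constants $\gamma,\gamma'$. If $\gamma\neq0$, then $h_1+\gamma f$ is irreducible with Newton polygon $\Delta$. It is then a scalar multiple of one of the factors on the left, which is absurd because $\varphi$ is not constant. So $\gamma=0$, and likewise $\gamma'=0$. Unique factorization now gives Laurent polynomials $h,a_0,a_1$, with $a_0,a_1$ coprime, such that
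\[ h_0-u_2f=ha_0^2,\qquad h_1=ha_0a_1,\qquad h_2-u_0f=ha_1^2. \]
In particular $\varphi=a_1/a_0$ on $C$.

The function $a_1/a_0$ is not of the form $R(\psi)$ with $\psi\in\CC(X)$ and $\deg R\geq2$, since that would give $h^0(Z)\geq3$. By Bertini's theorem a general $a_0-sa_1$ is irreducible. Replace $a_0$ by it, and $Z$ by the corresponding member of the pencil.

We arrive at the following situation. The Newton polygon $G$ of $a_0$ contains that of $a_1$. The section $a_0$ of $G$ defines an integral curve $\Gamma$ that avoids the torus-fixed points and meets $C$ transversally along $Z$. The section $a_1$ does not vanish at any $z_i$. Finally $0\neq ha_0^2\in U$, so $\Delta$ contains a translate of $2G$. Up to translation there are finitely many such $G$, and we fix one.

\medskip\noindent\emph{Step 3: $G$ is a segment.}
The segment is primitive, so $|Z|$ is the pencil of a monomial. Its degree $k=G\cdot L$ is a width of $\Delta$, so $1\leq k-c+1$. This is the required bound for $\varepsilon=0$.

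The case $\varepsilon=1$ does not occur. If the monomial had value $0$ at all three points of $D$, or $\infty$ at all three, the three normals would lie in an open half-plane. Any other common value would make the three edges parallel.

From now on $G$ is two-dimensional.

\medskip\noindent\emph{Step 4: $G\cdot M\geq2G^2-1$.}
The divisor of the section $ha_0^2$ of $L$ is $2\Gamma+R$ with $R$ effective. So
\[ G\cdot(M-2G)=\Gamma\cdot(R-\partial)\geq-j, \]
where $j$ is the intersection number of $\Gamma$ with the components of $\partial$ that are not in $R$.

Suppose $j\geq2$. Then $ha_0^2\in U_1\setminus V^\circ$ defines a line $\Lambda\subseteq\PP^2$. On a component not in $R$, the divisor of $ha_0^2$ is the sum of $B-D$ and $\pi^*\Lambda$. Both summands are reduced there, and the second consists of at most one point. But $ha_0^2$ vanishes doubly on $\Gamma$. So the $j$ intersections are transversal and occur at points of $B-D$, which $\pi$ maps to points of $\Lambda$ on different sides of the triangle, away from the vertices.

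It follows that $\Lambda$ passes through no vertex, so $R$ contains no component of $\partial$. Then $\Gamma$ cuts out a subdivisor of $B-D$ on $\partial$, contradicting $(\star)$.

\medskip\noindent\emph{Step 5: counting on $\Gamma$.}
At a point of $\Gamma\cap C$ outside $Z$ the function $\varphi$ is regular, so locally $a_1\in(a_0,f)$. Hence the rational section $a_1/f$ of $(G-L)|_\Gamma$ has simple poles along $Z$ and is regular elsewhere. This has two consequences.

First, $k\geq G\cdot(L-G)$. By Step 4 and $G\cdot\partial\geq3$ we have $G\cdot L>2G^2$, and therefore $2k>G\cdot L$.

Second, for $\sigma\in H^0(\Gamma,M)$ we can apply the residue theorem to the section $\sigma a_1/f$ of $\omega_\Gamma(Z)$. This gives a non-trivial relation among the evaluations of $H^0(\Gamma,M)$ at the $z_i$. By uniqueness it is $\lambda$.

So \eqref{relation} holds on the subspace $U_\Gamma=H^0(\Gamma,M)+U|_\Gamma$ of $H^0(\Gamma,L)$. No non-zero element of $U_\Gamma$ vanishes on $2Z$, for degree reasons. As in Step 1, the pairs $(Z,\lambda)$ on a given $\Gamma$ therefore depend on at most $2k-\dim U_\Gamma$ parameters. Let $\eta$ be the rank of the restriction map $U\to H^0(\Gamma\cap\partial,L)$. Riemann--Roch gives
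\[ \dim U_\Gamma\geq G\cdot M-\tfrac12(G^2-G\cdot\partial)+\eta,\qquad\dim|G|=\tfrac12(G^2+G\cdot\partial). \]

We have $\eta\geq1$. Otherwise $f$ vanishes on $\Gamma\cap\partial$, so $\Gamma\cap\partial=B$ by $(\star)$, and $G$ is a translate of $\Delta$. This is impossible because $\Delta$ contains a translate of $2G$.

For $\varepsilon=1$ we gain one more. The curves $\Gamma$ through a point of $B-D$ have codimension one in $|G|$. For the other curves $\eta\geq2$, because $\pi(\Gamma\cap\partial)$ is not a single point. Indeed, the normals of $G$ do not lie in a half-plane, whereas by the choice of $D$ the rays of the components contracted to one vertex do.

Altogether, letting $\Gamma$ vary in $|G|$ and $f$ in $f+V^\circ$, the pairs $(Z,\lambda)$ depend on at most $2k-G\cdot(M-G)-1-\varepsilon$ parameters. Each $Z$ imposes $k-1$ conditions on $f$, and $\lambda$ can be scaled. So for general $f$ the divisors $Z$ form a set of dimension at most
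\[ k-G\cdot(M-G)-1-\varepsilon. \]
By Step 4 and \eqref{numerical}, this is at most $k-c+1-\varepsilon$.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

Let $\Delta\not\cong\Sigma,\Upsilon$ and $c=c(\Delta)$. We have to show that $b_{N-1-c}=0$. The coordinate ring of $X_\Delta$ is Cohen--Macaulay of codimension $N-3$, which settles the case $c=1$. So assume $c\geq2$.

\subsection{Checking the numerical conditions}

We use three known facts about lattice polygons.
\begin{enumerate}
\item[(i)] One has $\lw(\Delta)=\lw(\Delta^{(1)})+2$, except that $\lw(\Delta)=\lw(\Delta^{(1)})+3$ if $\Delta\cong d\Sigma$ with $d\geq2$. Here $\lw(\emptyset)=-1$. See \cite[Thm.\,4]{CC1} or \cite[Thm.\,13]{LS}.
\item[(ii)] A lattice polygon of lattice width $w$ has area at least $3w^2/8$; see~\cite{FM}.
\item[(iii)] If $\Delta^{(1)}$ is two-dimensional, then $\Delta$ lies in the polygon obtained by moving each edge of $\Delta^{(1)}$ outwards over lattice distance one; see~\cite{HS}.
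\end{enumerate}
Put $w=\lw(\Delta^{(1)})$. By (i) we have $w\geq c-2\geq0$, so $g\geq1$.

\begin{lemma}\label{genus}
One has $g\geq2c-3$.
\end{lemma}

\begin{proof}
We may assume $g\leq2w$, so that $\Delta^{(1)}$ is two-dimensional. If it has $v$ boundary lattice points, then Pick's theorem and (ii) give $3w^2/8+v/2+1\leq g\leq2w$. This forces $v=3$ and $(w,g)\in\{(2,4),(3,6)\}$.

So $\Delta^{(1)}$ is a triangle with primitive edges and lattice heights $2g-5$. By (iii), $\Delta$ lies in a copy of it that is dilated by $(2g-2)/(2g-5)$. If $g=6$ this gives $c\leq30/7$, so $c\leq4$. If $g=4$ we may assume $\Delta\subseteq2\Upsilon$. Then $c\leq3$, because proper lattice subpolygons of $2\Upsilon$ have width at most $3$.
\end{proof}

\begin{lemma}\label{mixed}
Condition \eqref{numerical} holds unless $\Delta\cong3\Upsilon$ or $\Delta$ is equivalent to a subpolygon of $(c+1)\Sigma$.
\end{lemma}

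\begin{proof}
Let $G\cdot M\geq2G^2-1$. First suppose $G\not\cong\Sigma,\Upsilon$. The class $M-\Delta^{(1)}$ is effective and mixed volumes are monotone. So Lemma~\ref{segments} gives $G\cdot M\geq G\cdot\Delta^{(1)}\geq2w$. The integer $G\cdot(M-G)$ is at least $(G\cdot M-1)/2$, hence at least $w\geq c-2$.

If $G=\Sigma$, then a translate of $\Delta$ lies in $s\Sigma$, where $s=G\cdot L$. Here $G\cdot(M-G)=s-4$, which is at least $c-2$ unless $s\leq c+1$.

If $G=\Upsilon$, again put $s=G\cdot L$. Then $s\geq8$ and $G\cdot(M-G)=s-6$, so we want $c\leq s-4$. Let $l_1,l_2,l_3$ be the lattice distances to the three supporting lines of $\Delta$ that have the same outer normals as $\Upsilon$. They are non-negative on $\Delta$ and have sum $s$. Up to a constant, each difference $l_i-l_j$ is three times a primitive linear form, and on $\Delta$ it takes values in $[-s,s]$. Hence $\lw(\Delta)\leq\lfloor2s/3\rfloor$, which suffices for $s\geq10$.

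For $s=9$, width $6$ requires each $l_i$ to attain the value $9$, so that $\Delta\cong3\Upsilon$. For $s=8$, two of the $l_i$ are congruent modulo $3$. Their difference then lies in $[-6,6]$, so $\lw(\Delta)\leq4$.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}

Take $C$, $B$ and $D$ as in Section~\ref{sec:choice}. Dividing the coordinate ring of $X_\Delta$ by $f$ gives the section ring of $K_C+B$ and preserves the Betti numbers. So $b_p=\dim K_{p,1}(K_C+B)$.

\subsubsection*{Case where \eqref{numerical} holds}

Lemma~\ref{genus}, Theorem~\ref{pencils} and Corollary~\ref{criterion}(b) give $K_{g+2-c,1}(K_C+D)=0$. Now add the $N-g-3$ points of $B-D$ one at a time. By Lemma~\ref{project} we obtain $b_{N-1-c}=0$.

\subsubsection*{Case $\Delta=3\Upsilon$}

Here $N=19$ and $c=6$, so we need $b_{12}=0$. We have $3\Upsilon=(4\Upsilon)^{(1)}$ and $c(4\Upsilon)=8$. The polygon $4\Upsilon$ satisfies \eqref{numerical} by Lemma~\ref{mixed}: it does not fit in $9\Sigma$, because $\Upsilon$ does not fit in $2\Sigma$.

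Theorem~\ref{pencils} and Corollary~\ref{criterion}(a) give $K_{12,1}(K_{C'})=0$ for the curve $C'$ of genus $19$ attached to $4\Upsilon$. Since $H^0(K_{C'})=V_{3\Upsilon}$, every Koszul cycle of $X_{3\Upsilon}$ is a Koszul cycle of $C'$, and the boundaries are the same. So $b_{12}=0$.

\subsubsection*{Case $\Delta\subseteq m\Sigma$ with $m=c+1$}

We use the regularity argument for plane curves that is familiar from \cite[II]{Gr} and \cite{Ap1}.

The polygon $\Delta$ meets all sides of $m\Sigma$. Otherwise it would fit in $c\Sigma$, whose proper lattice subpolygons have width less than $c$, while $c(c\Sigma)=c-1$. Since $\lw(\Delta)\geq m-1$, the plane curve $f=0$ has multiplicity at most one at each coordinate point. So $C$ is a smooth plane curve of degree $m$, and $B$ is the set of its points on the coordinate lines.

We claim that $B$ is not collinear. If it were, two of the coordinate lines would each meet $C$ in a single point. As $f$ is general, the corresponding two sides of $m\Sigma$ would each meet $\Delta$ in just one corner. Say these sides are the coordinate axes.
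\begin{itemize}
\item If $(0,0)\notin\Delta$, then $\Delta$ contains $(m,0)$ and $(0,m)$. So $B$ contains the origin and $m$ points at infinity, and is not collinear.
\item If $(0,0)\in\Delta$, then $\Delta\subseteq\conv\{(0,0),(m-1,1),(1,m-1)\}\cong\Upsilon_{m-2}$. The width forces equality. This contradicts $c(\Delta)=m-1$ if $m\geq4$, and $\Delta\not\cong\Upsilon$ if $m=3$.
\end{itemize}

Let $V=H^0(C,L)$, where $L|_C=K_C+B$. Let $\cE$ be the kernel of $V\otimes\cO_{\PP^2}\to L|_C$, which is a vector bundle on $\PP^2$. We have $H^1(\cE)=0$, and by the claim
\[ H^2(\cE(-1))=H^1(C,L(-1))=H^0(\cO_C(1)(-B))^*=0. \]
So $\cE$ is $1$-regular. Then $\wpow{c-1}\cE$ is $(c-1)$-regular \cite[\S1.8]{La}, and in particular $H^1(\wpow{c-1}\cE\otimes\cO(c-2))=0$.

Let $\mathcal M$ be the kernel of $V\otimes\cO_C\to L|_C$. There is an exact sequence
\[ 0\to\wpow{c-1}\cE\to\wpow{c-1}V\otimes\cO_{\PP^2}\to\wpow{c-2}\mathcal M\otimes L\to0. \]
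Twisting by $\cO(c-2)$, which restricts to $K_C$, shows that
\[ \wpow{c-1}V\otimes H^0(K_C)\to H^0(\wpow{c-2}\mathcal M\otimes L\otimes K_C) \]
is surjective. By Serre duality, in the form \cite[I, \S2.c]{Gr}, the cokernel of this map is dual to $K_{\dim V-c,1}(L|_C)$. As $\dim V=N-1$, we get $b_{N-1-c}=0$. This completes the proof. \qed

\end{document}
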